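\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\LL{{\mathcal L}}
\def\FF{{\mathcal F}}
\def\Vol{{\rm Vol}}
\def\Disc{{\rm Disc}}
\def\Stab{{\rm Stab}}
\def\Gal{{\rm Gal}}
\def\Tr{{\rm Tr}}
\def\Cl{{\rm Cl}}
\def\rd{{\rm rd}}
\def\rad{{\rm rad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\begin{document}

\title{Number fields having prescribed ramification, and\\ the average rank of elliptic curves ordered by conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bhargava and Shankar proved that the $2$-Selmer group of an elliptic curve over $\Q$ has average size $3$ when the curves are ordered by height. We prove the same for all elliptic curves ordered by conductor, assuming Vojta's truncated height inequality, a proof of which has recently been announced. We likewise obtain the averages $4$, $7$ and $6$ for the $3$-, $4$- and $5$-Selmer groups, so that the average rank by conductor is at most $1.05$.

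The main step is to deduce from Vojta's inequality that only $O(N^\epsilon)$ number fields of a given degree are unramified outside $N$. This also gives the $\epsilon$-conjecture for torsion in class groups. For curves whose height is at most a certain power $\kappa>1$ of the conductor, and for all curves ordered by Faltings height, we obtain the averages unconditionally.
\end{abstract}

\section{Introduction}

\subsection{Average ranks of elliptic curves ordered by conductor}

Write each elliptic curve $E$ over $\Q$ as $E_{A,B}:y^2=x^3+Ax+B$, with a pair $(A,B)\in\Z^2$ that is {\it minimal}: no prime $p$ has both $p^4\mid A$ and $p^6\mid B$. We denote the height of $E$ by $H(E)=\max\{4|A|^3,27B^2\}$, its conductor by $C(E)$, its minimal discriminant by $\Delta_{\min}(E)$, and its $n$-Selmer group by $S_n(E)$.

The conjectures of Goldfeld and Katz--Sarnak predict that elliptic curves have average rank $1/2$. They arise from families of $L$-functions, for which the natural ordering is by conductor. Bhargava and Shankar \cite{BS2} showed that $S_2(E)$ has average size $3$, and hence that the average rank is bounded, for the ordering by height. The conductor can be far smaller than the height, and the corresponding statement for the conductor has remained open.

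We deduce it from Vojta's height inequality with truncated counting function \cite[Conjecture~2.3]{Vojta}. We state this inequality in \S\ref{secvojta} and call it {\it Vojta's inequality}. A proof has been announced by OpenAI; see \cite[Theorem~2.2]{JOP}. We have not examined that proof, so we name the inequality as a hypothesis wherever it is used. No other unproved statement is assumed.

\begin{theorem}\label{main}
Assume Vojta's inequality. Then
$$\lim_{X\to\infty}\ \frac{\sum_{C(E)<X}\#S_2(E)}{\sum_{C(E)<X}1}\;=\;3,$$
where both sums run over all elliptic curves over $\Q$ of conductor less than $X$.
\end{theorem}

The proof applies to the $3$-, $4$- and $5$-Selmer groups as well, and to every {\it large} family of curves (see \S\ref{secprelim}). Examples of large families are the family of all curves, the semistable curves, and any family cut out by finitely many congruences on $A$ and $B$. Let $\sigma(n)$ be the sum of the divisors of $n$.

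\begin{theorem}\label{mainall}
Assume Vojta's inequality. Let $n\in\{2,3,4,5\}$, and order the curves of a nonempty large family by $C(E)$ or by $|\Delta_{\min}(E)|$. Then $S_n(E)$ has average size $\sigma(n)$.
\end{theorem}

The rank $r$ of $E$ satisfies $20r-15\leq5^r\leq\#S_5(E)$. The case $n=5$ therefore gives:

\begin{corollary}\label{correank}
Assume Vojta's inequality. For all elliptic curves over $\Q$, ordered by conductor, the limsup of the average rank is at most $1.05$.
\end{corollary}

Vojta's inequality is needed only for curves whose height exceeds their conductor by a power. Without it we prove the following.

\begin{theorem}\label{uncond}
There is a constant $\kappa>1$ such that, for $n\in\{2,3,4,5\}$ and every nonempty large family $F$, the group $S_n(E)$ has average size $\sigma(n)$ over
\begin{itemize}
\item[{\rm (a)}] the curves in $F$ with $H(E)\leq C(E)^\kappa$, ordered by conductor;
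\item[{\rm (b)}] all curves in $F$, ordered by Faltings height.
\end{itemize}
\end{theorem}

For the ordering by height, the averages $\sigma(n)$ are the main results of \cite{BS2,BS3,BS4,BS5}. Later work has bounded the second moment of $\#S_2(E)$ \cite{BSS}, found a secondary term in the first moment \cite{ST}, and treated other global fields \cite{BSW}, always by height. For the ordering by conductor, Shankar, Shankar and Wang \cite{SSW} obtained the average $3$ in the family of curves that have good reduction at $2$ and $3$, have $j$-invariant bounded by the logarithm of the discriminant, and have $\Delta_{\min}(E)/C(E)$ squarefree. Theorem~\ref{main} has none of these restrictions.

Even the denominator in Theorem~\ref{main} has been understood only recently. Chan and Koymans \cite{CK} counted elliptic curves by minimal discriminant under the $abc$ conjecture. Jeong, Oh and Park \cite{JOP} deduced from Vojta's inequality that there are $\sim cX^{5/6}$ curves of conductor less than $X$. They show that the curves of large height are fewer by a power of $X$, and we use this. It does not suffice for Theorem~\ref{main}, because the available bound for a single $2$-Selmer group \cite{BSTTTZ} is a fixed positive power of the conductor. A sparse set of curves could thus still dominate the average.

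\subsection{Counting number fields having prescribed ramification}

By Hermite's theorem, finitely many number fields of a given degree are unramified outside a given finite set of primes. The {\it discriminant multiplicity conjecture} asserts that only $O_{d,\epsilon}(|D|^\epsilon)$ fields of degree $d$ have discriminant $D$. It is known to imply the conjectured bound $|\Disc(K)|^\epsilon$ for the $\ell$-torsion in the class group of $K$; see \cite{BrSi,Duke,PTW} for these conjectures and the relations between them. Our main new tool is the following theorem, which contains the discriminant multiplicity conjecture.

\begin{theorem}\label{fields}
Assume Vojta's inequality. For every $d\geq1$ and $\epsilon>0$, the number of number fields of degree $d$ that are unramified at all primes not dividing a positive integer $N$ is $O_{d,\epsilon}(N^\epsilon)$.
\end{theorem}

\begin{corollary}\label{pointwise}
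Assume Vojta's inequality, and let $n\geq2$ and $\epsilon>0$. Then:
\begin{itemize}
\item[{\rm (a)}] $\#S_n(E)=O_{n,\epsilon}(C(E)^\epsilon)$ for every elliptic curve $E$ over $\Q$;
\item[{\rm (b)}] $\#\Cl(K)[n]=O_{d,n,\epsilon}(|\Disc(K)|^\epsilon)$ for every number field $K$ of degree $d$.
\end{itemize}
\end{corollary}

Theorem~\ref{fields} also shows that there are $O_{d,\epsilon}(X^{1+\epsilon})$ fields of degree $d$ with absolute discriminant less than $X$.

To prove it, we represent each field by the vector of conjugates of a shortest integer of trace zero. If there were many fields, then many of these vectors would lie close together. Take $m$ such vectors, and view them as one point $P$ on a subvariety $Y$ of a large affine space. Since the fields ramify at the same primes, Vojta's inequality bounds a suitable height of the tangent space $T_PY$ by a multiple of $\log N$ that does not grow with $m$. Since the vectors are shortest and close together, that same height is at least a multiple of $\log N$ that grows linearly with $\dim Y$. So the points $P$ are confined to a variety of bounded dimension. For large $m$ this is impossible.

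Short trace zero integers are a classical means of counting fields; see \cite{Schmidt}. Applying a Diophantine conjecture to a power of a variety goes back to Caporaso, Harris and Mazur \cite{CHM}, and McKinnon \cite{McK} used Vojta's conjecture to show that rational points repel one another. Closest to our argument is \cite{JOP}, where Vojta's inequality is applied near the diagonal of $(\P^1)^m$. From there we take the idea of using many nearby points, and the polynomial argument that ends the proof of Proposition~\ref{vectors}. What is added here is the lower bound for tangent spaces at shortest vectors. It holds for every $Y$, and so it also controls the exceptional sets in Vojta's inequality.

\subsection{From heights to conductors}

We divide the curves of conductor less than $X$ according to the size of $H(E)/C(E)$.
\begin{itemize}
\item When this ratio is bounded, the method of \cite{BS2,BS3,BS4,BS5} gives the average $\sigma(n)$.
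\item When it is large but at most a small power of $X$, we bound the number of Selmer elements by counting lattice points. Here no factor $X^\epsilon$ may be lost.
\item When it is larger still, we combine the count of \cite{JOP} with Corollary~\ref{pointwise}(a).
\end{itemize}
A division of this kind is used in \cite{SSW}.

Section~2 contains the proofs of Theorem~\ref{fields} and Corollary~\ref{pointwise}. Section~3 treats the three ranges above and proves Theorems~\ref{main}, \ref{mainall} and \ref{uncond}.

\section{The number of number fields having prescribed ramification}

We regard $\Qbar$ as a subfield of $\C$. For a place $v$ of a number field $F$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\Q$, and put $w_v=[F_v:\Q_v]/[F:\Q]$. The $w_v$ above any one place of $\Q$ sum to $1$, and $\sum_vw_v\log|x|_v=0$ for $x\in F^\times$. All heights in this section are absolute and logarithmic, and $h$ is the Weil height on $\A^M\subset\P^M$.

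Let $\rd(F)=|\Disc(F)|^{1/[F:\Q]}$. Throughout, $N$ is a squarefree positive integer. The standard bound for the different gives
\begin{equation}\label{rd}
\rd(F)\ll_r N\quad\mbox{if $[F:\Q]\leq r$ and $F$ is unramified outside $N$.}
\end{equation}

\subsection{Vojta's inequality}\label{secvojta}

Let $W$ be a smooth projective variety over a number field $k$, with canonical divisor $K_W$, and let $D$ be a reduced normal crossings divisor on $W$. Fix a finite set $S_0$ of places of $k$ containing the infinite ones, and a proper model $\mathcal W$ of $W$ over the $S_0$-integers. Let $\mathcal D$ be the closure of $D$ in $\mathcal W$. For an algebraic point $P$ outside $D$, put
$$N^{(1)}(P)=\frac1{[k(P):\Q]}\sum_{\mathfrak p}\log{\rm Nm}(\mathfrak p),$$
where $\mathfrak p$ runs over the primes of $k(P)$, not above $S_0$, at which $P$ reduces into $\mathcal D$.

\vspace{.1in}
\noindent{\bf Vojta's inequality.} {\it For all such data, every big line bundle $L$ on $W$, every $r\geq1$ and every $\epsilon>0$, there is a proper closed subset $Z\supset D$ of $W$ such that
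\begin{equation}\label{vojta}
h_{K_W+D}(P)\leq N^{(1)}(P)+\log\rd(k(P))+\epsilon\,h_L(P)+O(1)
\end{equation}
for all $P\in(W\setminus Z)(\Qbar)$ with $[k(P):k]\leq r$.}

\subsection{An upper bound for heights of tangent spaces}

Let $Y\subset\A^M$ be an irreducible closed subvariety over $\Qbar$ of dimension $e\geq1$. Let $\LL$ be a finite set of linear forms over $\Qbar$ containing the coordinates $x_1,\ldots,x_M$, and let $\LL'$ consist of those forms in $\LL$ that are not identically zero on $Y$.

Let $P$ be a smooth point of $Y$ whose coordinates are algebraic integers, and at which no form in $\LL'$ vanishes. Choose a generator $\tau$ of the line $\bigwedge^eT_PY\subset\bigwedge^e\Qbar^M$, and a number field $F$ over which $P$, $\tau$ and $\LL$ are defined. We write $v\mid N\infty$ if $v$ is infinite or lies above a prime factor of $N$. Define
$$
\|\tau\|_v=\left\{\begin{array}{ll}
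\displaystyle\max_{\ell_1,\ldots,\ell_e\in\LL'}\frac{|(\ell_1\wedge\cdots\wedge\ell_e)(\tau)|_v}{|\ell_1(P)\cdots\ell_e(P)|_v}&\mbox{if }v\mid N\infty,\\[.2in]
\displaystyle\max_{j_1,\ldots,j_e}|(x_{j_1}\wedge\cdots\wedge x_{j_e})(\tau)|_v&\mbox{otherwise,}
\end{array}\right.
$$
and set
$$t_N(P)=\sum_vw_v\log\|\tau\|_v.$$
This number does not depend on the choice of $\tau$ or $F$. A form in $\LL\setminus\LL'$ vanishes on $T_PY$, and the coordinates of $P$ are integral. Hence
\begin{eqnarray}
|(\ell_1\wedge\cdots\wedge\ell_e)(\tau)|_v&\leq&|\ell_1(P)\cdots\ell_e(P)|_v\,\|\tau\|_v\qquad(v\mid N\infty,\ \ \ell_j\in\LL),\label{logbound}\\
|(x_{j_1}\wedge\cdots\wedge x_{j_e})(\tau)|_v&\leq&\|\tau\|_v\qquad(\mbox{all finite }v).\label{plucker}
\end{eqnarray}

\begin{proposition}\label{upper}
Assume Vojta's inequality, and fix $Y$, $\LL$ and $r\geq1$. There is a dense open subset $Y^\circ$ of the smooth locus of $Y$, on which no form in $\LL'$ vanishes, such that
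$$t_N(P)\leq\log N+\log\rd(\Q(P))+h(P)+O(1)$$
for every $N$ and every $P\in Y^\circ(\Qbar)$ having integral coordinates and degree at most $r$. The implied constant is independent of $P$ and $N$.
\end{proposition}

\begin{proof}
By resolution of singularities, there is a birational morphism $\pi$ from a smooth projective variety $W$ onto the closure of $Y$ in $\P^M$ with the following properties. Every $\ell\in\LL'$ defines a morphism $W\to\P^1$, and the zeros and poles of all these functions lie in a reduced simple normal crossings divisor $D$. Let $k$ be a number field over which everything is defined. For $\ell_1,\ldots,\ell_e\in\LL'$, the form
$$\theta=\frac{d\ell_1}{\ell_1}\wedge\cdots\wedge\frac{d\ell_e}{\ell_e}$$
is a global section of $K_W+D$. Take $S_0$ so large that $W$ has a smooth projective model $\mathcal W$ to which the finitely many morphisms $\ell$ and sections $\theta$ extend.

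At a place $v$ not above $S_0$, the model gives a metric $\|\cdot\|'_v$ on $K_W+D$. It also gives a function $\lambda_v(P)=-\log|f(P)|_v\geq0$, where $f$ is a local equation for $\mathcal D$ at the reduction of $P$. At the places above $S_0$ choose any locally bounded metrics. Apply (\ref{vojta}) with $L=\pi^*\mathcal O(1)$ and $\epsilon=1$. Let $Y^\circ$ be a dense open subset of $Y$ that avoids $\pi(Z)$ and over which $\pi$ is an isomorphism.

Let $P\in Y^\circ$ be as in the statement, and take $F\supset k(P)$. Let $\omega$ be the top-degree covector at $P$ with $\omega(\tau)=1$. It is a nonzero vector in the fiber of $K_W+D$ at $P$, so
$$h_{K_W+D}(P)=-\sum_vw_v\log\|\omega\|'_v+O(1).$$
A top-degree form $\eta$ that is regular at $P$ takes the value $\eta(\tau)\omega$ there. Thus $|\eta(\tau)|_v=\|\eta(P)\|'_v/\|\omega\|'_v$.

The sections $\theta$ have bounded norm at every place, and norm at most $1$ away from $S_0$. Therefore
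$$\log\|\tau\|_v\leq-\log\|\omega\|'_v+c_v$$
for all $v$, where $c_v$ is bounded and vanishes away from $S_0$. (For $v\nmid N\infty$ we use that the second maximum defining $\|\tau\|_v$ is at most the first, as $P$ is integral.)

Let $\mathcal G$ be the set of places $v\nmid N\infty$ that are not above $S_0$. For $v\in\mathcal G$ we can do better. Each $x_j$ is either zero or a morphism $\mathcal W\to\P^1$ with $|x_j(P)|_v\leq1$, so it is regular at the reduction of $P$. Thus $\eta=dx_{j_1}\wedge\cdots\wedge dx_{j_e}$ is a regular form there, with no pole along $\mathcal D$. This means that $\log\|\eta(P)\|'_v\leq-\lambda_v(P)$, and so
$$\log\|\tau\|_v\leq-\log\|\omega\|'_v-\lambda_v(P)\qquad(v\in\mathcal G).$$
Summing over all places, we obtain
$$t_N(P)\leq h_{K_W+D}(P)-\sum_{v\in\mathcal G}w_v\lambda_v(P)+O(1).$$
In $N^{(1)}(P)$, the primes above $N$ contribute at most $\log N$, and the others contribute at most $\sum_{v\in\mathcal G}w_v\lambda_v(P)$. Since $\rd(k(P))\leq\rd(k)\,\rd(\Q(P))$, the proposition follows from (\ref{vojta}).
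\end{proof}

\subsection{Minimal vectors}

Fix $d\geq2$ and a divisor $d'<d$ of $d$. Split $\{1,\ldots,d\}$ into $d'$ blocks of equal size, and let $\Pi\subset\A^d$ be the subspace on which the coordinates in each block sum to zero. We write $|\cdot|$ for the Hermitian length on $\C^d$. Implied constants in this subsection depend only on $d$.

Let $L$ be a field of degree $d$, unramified outside $N$, with a subfield $K$ of degree $d'$. Number the embeddings $\sigma_1,\ldots,\sigma_d:L\to\Qbar$ so that two lie in the same block exactly when they agree on $K$. Put
$$\iota(\beta)=(\sigma_1\beta,\ldots,\sigma_d\beta),\qquad\Lambda=\{\beta\in\mathcal O_L:\Tr_{L/K}\beta=0\}.$$
Then $\iota(\Lambda)$ is a lattice of rank $d-d'$ that spans $\Pi$. Choose a nonzero $\alpha\in\Lambda$ with $|\iota(\alpha)|$ as small as possible. Any vector $z=\iota(\alpha)$ obtained in this way is called {\it $N$-minimal}. We have
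\begin{equation}\label{size}
1\leq|z|\ll N^{d/2}.
\end{equation}
Indeed, all nonzero vectors in $\iota(\mathcal O_L)$ have length at least $1$. By Minkowski's second theorem and (\ref{rd}), there is then a $\beta\in\mathcal O_L\setminus K$ with $|\iota(\beta)|\ll N^{d/2}$. The element $[L:K]\beta-\Tr_{L/K}\beta$ of $\Lambda$ is nonzero and satisfies the same bound.

By a {\it cyclic form} we mean a linear form $\sum_{j=0}^{f-1}\zeta^jx_{a_j}$ on $\A^d$, where $a_0,\ldots,a_{f-1}$ are distinct and $\zeta^f=1$. There are finitely many of these, and the coordinates are among them.

\begin{lemma}\label{dual}
Let $z=\iota(\alpha)$ be $N$-minimal. Let $F$ be a finite Galois extension of $\Q$ containing the fields $\sigma_a(L)$ and all roots of unity of order at most $d$. The space of linear forms on $\Pi$ has a basis, defined over $F$, each of whose members $y$ has the following expressions on $\Pi$.
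\begin{itemize}
\item[{\rm (a)}] If $v$ is infinite, then $y=\sum c_ax_a$ with $|c_a|_v\ll1/|z|$.
\item[{\rm (b)}] If $v\mid p$, then $y=\sum c_ax_a$, where $|c_a|_v\leq1$ if $p\nmid N$, and $|c_a|_v\ll1$ if $p\leq d$.
\item[{\rm (c)}] If $v\mid p$ and $p>d$, then $y=\sum c_\ell\,\ell$, a sum over cyclic forms, with $|c_\ell\,\ell(z)|_v\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a reduced basis $b_1,\ldots,b_{d-d'}$ of $\Lambda$, so that $\prod|\iota(b_s)|$ is at most a constant times the covolume of $\iota(\Lambda)$. We take the basis dual to the vectors $\iota(b_s)$. Let $y$ be its $s$-th member.

By Cramer's rule, Hadamard's inequality and the minimality of $z$,
$$|y(x)|\ll|x|/|\iota(b_s)|\leq|x|/|z|\qquad(x\in\Pi(\C)).$$
The trace form is nondegenerate on $\Lambda\otimes\Q$, so $y=\sum\sigma_a(\gamma)x_a$ for some $\gamma\in\Lambda\otimes\Q$. Taking for $x$ the complex conjugate of $\iota(\gamma)$ gives $|\iota(\gamma)|\ll1/|z|$. This bounds every conjugate of $\gamma$, and proves (a).

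Since $\mathcal O_L/\Lambda$ is torsion-free, the $b_s$ extend to a basis of $\mathcal O_L$. Passing to the trace-dual basis, we find that also $y=\sum\sigma_a(\beta)x_a$ on $\Pi$, where $\beta$ lies in the inverse different of $L$. The different is prime to $p$ when $p\nmid N$, and its exponents are bounded in terms of $d$. This proves (b).

Now let $v\mid p$ with $p>d$. The Galois closure of $L$ is at most tamely ramified at $p$. Hence $|\sigma_a(\beta)|_v<p$ for all $a$, and the inertia group of $v$ permutes the $\sigma_a$ through the powers of a single permutation $g$. Let $(a_0,\ldots,a_{f-1})$ be a cycle of $g$, and for $\zeta^f=1$ put $\ell_\zeta=\sum_j\zeta^jx_{a_j}$. Fourier inversion gives
$$\sum_j\sigma_{a_j}(\beta)\,x_{a_j}=\frac1f\sum_{\zeta^f=1}\ell_{\zeta^{-1}}(\iota(\beta))\;\ell_\zeta .$$
As $p\nmid f$, it suffices to show that $\xi=\ell_{\zeta^{-1}}(\iota(\beta))\,\ell_\zeta(z)$ satisfies $|\xi|_v\leq1$. An element of the inertia group that acts as $g^t$ fixes $\zeta$, and so multiplies the two factors of $\xi$ by $\zeta^t$ and $\zeta^{-t}$. Thus $\xi$ is fixed by inertia, and $|\xi|_v$ is zero or an integral power of $p$. But $|\xi|_v<p$, since $z$ is integral. This proves (c).
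\end{proof}

\subsection{A lower bound for heights of tangent spaces}

Fix $\delta>0$ and an integer $m\geq2$. An {\it $N$-cluster} is a point $P=(z_1,\ldots,z_m)\in\Pi^m$ such that every $z_i$ is $N$-minimal and
$$|z_i-z_1|\leq\tfrac12N^{-\delta}|z_1|\qquad(1\leq i\leq m).$$
The $z_i$ may come from different fields, and they need not be distinct. Denote the coordinates on $(\A^d)^m$ by $x_{i,a}$. From now on, $\LL$ consists of the cyclic forms on each of the $m$ factors, together with all the differences $x_{i,a}-x_{1,b}$ with $i\geq2$.

\begin{proposition}\label{lower}
Let $Y\subset\Pi^m$ be an irreducible closed subvariety of dimension $e\geq d$. Let $P$ be an $N$-cluster that is a smooth point of $Y$, and at which no form in $\LL'$ vanishes. Then
$$t_N(P)\geq(e-d)\,\delta\log N-O_{d,m}(1).$$
\end{proposition}

\begin{proof}
Take $F$ to be Galois and sufficiently large, and apply Lemma~\ref{dual} to each $z_i$. Together, the resulting forms are a basis for the linear forms on $\Pi^m$. Hence some wedge product $\Theta$ of $e$ of them has $\Theta(\tau)\neq0$. We compare $|\Theta(\tau)|_v$ with $\|\tau\|_v$ by expanding each factor of $\Theta$ in a way suited to $v$.

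Suppose that $v\mid p$. If $p\nmid N$, then Lemma~\ref{dual}(b) and (\ref{plucker}) give $|\Theta(\tau)|_v\leq\|\tau\|_v$. If $p\mid N$ and $p>d$, then Lemma~\ref{dual}(c) and (\ref{logbound}) give the same inequality. For $p\leq d$, it holds up to a bounded factor by Lemma~\ref{dual}(b) and (\ref{plucker}).

Suppose that $v$ is infinite, so that $|\cdot|_v=|\sigma(\cdot)|$ for some $\sigma\in\Gal(F/\Q)$. Put $R=|z_1|$; then $|z_i|\asymp R$ for all $i$. The automorphism $\sigma$ permutes the coordinates of each $z_i$. So for every $i\geq2$ and every $a$, there is an index $b=b(i,a)$ with
$$|(x_{i,a}-x_{1,b})(P)|_v\leq N^{-\delta}R.$$
These differences and the $d$ coordinates $x_{1,b}$ form a basis for the linear forms on $(\A^d)^m$. By Lemma~\ref{dual}(a), each factor of $\Theta$ is a combination of this basis with coefficients $O(1/R)$. A nonzero wedge product of $e$ members of the basis contains at least $e-d$ differences, and $|x_{1,b}(P)|_v\leq R$. Therefore (\ref{logbound}) gives
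$$|\Theta(\tau)|_v\ll N^{-(e-d)\delta}\,\|\tau\|_v.$$
The proposition now follows from the product formula for $\Theta(\tau)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{fields} and Corollary~\ref{pointwise}}

\begin{proposition}\label{vectors}
Assume Vojta's inequality. Then there are $O_{d,\epsilon}(N^\epsilon)$ vectors that are $N$-minimal.
\end{proposition}

\begin{proof}
Fix $\delta>0$ and an integer $m>d+(d+2)/\delta$. Let $Z(N_0)$ be the Zariski closure of the set of all $N$-clusters with $N\geq N_0$. These closed sets decrease as $N_0$ grows, so they equal a fixed closed set $Z$ for all large $N_0$. We claim that $\dim Z<m$.

Suppose that $Z$ has a component $Y$ of dimension $e\geq m$. Let $Y^\circ$ be given by Proposition~\ref{upper} with $r=(d!)^m$. By the definition of $Z$, the set $Y^\circ$ contains $N$-clusters $P$ with $N$ arbitrarily large. For such a point, $\Q(P)$ has degree at most $r$ and is unramified outside $N$. Thus $\log\rd(\Q(P))\leq\log N+O(1)$ by (\ref{rd}). The coordinates of $P$ are integral and are permuted by conjugation, so $h(P)\leq\frac d2\log N+O(1)$ by (\ref{size}). Propositions~\ref{upper} and \ref{lower} now give
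$$(e-d)\,\delta\log N\leq\Bigl(2+\frac d2\Bigr)\log N+O(1).$$
For large $N$ this contradicts the choice of $m$, and the claim follows.

For each $a$, the image of $Z$ under $(x_{1,a},\ldots,x_{m,a})$ is therefore not dense in $\A^m$. Fix a nonzero polynomial $f_a$ that vanishes on it. These polynomials do not depend on $N$.

Let $N$ be large. Divide the range (\ref{size}) dyadically, and cover each shell $R\leq|z|<2R$ in $\C^d$ by cubes of diameter $\frac12N^{-\delta}R$. This splits the $N$-minimal vectors into $O(N^{2d\delta}\log N)$ sets $\mathcal T$, such that every element of $\mathcal T^m$ is an $N$-cluster and hence lies in $Z$. If $\mathcal T_a$ is the set of $a$-th coordinates of the vectors in $\mathcal T$, then $f_a$ vanishes on $\mathcal T_a^m$. This forces $\#\mathcal T_a\leq\deg f_a$, and so $\#\mathcal T\leq\prod_a\deg f_a=O(1)$.

For bounded $N$, Hermite's theorem shows that there are only finitely many $N$-minimal vectors. Since $\delta$ was arbitrary, the proposition follows.
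\end{proof}

\noindent{\bf Proof of Theorem~\ref{fields}:} We may take $N$ to be squarefree. We count subfields of $\Qbar$, by induction on $d$; the case $d=1$ is trivial. Given $L$ of degree $d\geq2$, choose a maximal proper subfield $K$, and form an $N$-minimal vector $z=\iota(\alpha)$ with $\sigma_1$ the inclusion. As $\alpha$ is nonzero and has trace zero to $K$, it does not lie in $K$. So $L=K(\alpha)$ is determined by $K$ and $z$. There are $O(N^\epsilon)$ choices for $K$ by induction, and $O(N^\epsilon)$ choices for $z$ by Proposition~\ref{vectors}. $\Box$

\vspace{.125in}
\noindent{\bf Proof of Corollary~\ref{pointwise}:} Let $K=\Q(E[n])$, a field of degree at most $n^4$. Restriction maps $S_n(E)$ to ${\rm Hom}(\Gal(\Qbar/K),E[n])$. Its kernel lies in $H^1(\Gal(K/\Q),E[n])$, and so has size $O_n(1)$. A homomorphism in the image cuts out a number field of degree at most $n^6$ that is unramified outside $nC(E)$, and each field arises from $O_n(1)$ homomorphisms. Thus (a) follows from Theorem~\ref{fields}.

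For (b), class field theory attaches to each homomorphism $\Cl(K)\to\Z/n\Z$ an unramified extension of $K$ of degree at most $n$. Each extension arises $O_n(1)$ times, and Theorem~\ref{fields} applies with $N=|\Disc(K)|$. $\Box$

\section{The average size of the Selmer groups of elliptic curves ordered by conductor}

In this section $n\in\{2,3,4,5\}$. Vojta's inequality is not used until \S\ref{secproofs}. For $(A,B)\in\R^2$, put $H=\max\{4|A|^3,27B^2\}$ and $\Delta=-16(4A^3+27B^2)$. For an elliptic curve $E=E_{A,B}$ with $(A,B)$ minimal, define
$$q(E)=|\Delta|/C(E)\in\Z_{>0},\qquad u(E)=H/|\Delta|\geq1/32 .$$
Thus $H(E)/C(E)=q(E)u(E)$.

\subsection{Preliminaries on Selmer groups and integral orbits}\label{secprelim}

For each prime $p$, let $\Sigma_p$ be a set of minimal pairs in $\Z_p^2$ that is open and closed in $\{\Delta\neq0\}$. Suppose that, for all large $p$, it contains every pair with $p^2\nmid\Delta$. We call the set $F$ of curves $E_{A,B}$ with $(A,B)\in\Sigma_p$ for all $p$ a {\it large family}, and put $\mu(F)=\prod_p\Vol(\Sigma_p)$. If $F$ is nonempty, then $\mu(F)>0$, and $F$ is large in the sense of \cite[\S3]{BS2}.

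\begin{theorem}[\cite{BS2,BS3,BS4,BS5}]\label{bs}
Order by height the curves of a nonempty large family whose discriminants have a given sign. Then $S_n(E)$ has average size $\sigma(n)$.
\end{theorem}

We also need the ingredients of the proof. For $n=2,3,4,5$, let $V$ be the space of binary quartic forms, ternary cubic forms, pairs of quaternary quadratic forms, or quintuples of alternating $5\times5$ matrices, respectively. A semisimple group $G$ acts on $V$. Its ring of invariants has two generators $A(v)$ and $B(v)$, which we scale by rational constants so that (P2) below holds. An element $v\in V(\Q)$ with $\Delta\neq0$ defines a class in $H^1(\Q,E_{A,B}[n])$. We call the class, and also $v$, {\it generic} if the class is nontrivial (for $n=2,3,5$), or if its image in $H^1(\Q,E_{A,B}[2])$ is nontrivial (for $n=4$).

The following facts are established in the four papers cited. The references in parentheses are to \cite{BS2}, which treats $n=2$.

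\begin{itemize}
\item[(P1)] Over an algebraically closed field of characteristic $0$, the elements with given invariants $(A,B)$, where $\Delta\neq0$, form a single $G$-orbit. Their stabilizers are isomorphic, as group schemes, to $E_{A,B}[n]$. (Theorem~3.2.)

\item[(P2)] The elements of $S_n(E_{A,B})$ correspond bijectively to the $G(\Q)$-classes of locally soluble $v\in V(\Z)$ with invariants $(A,B)$. (Theorem~3.5.)

\item[(P3)] For $v\in V(\Z_p)$ with $\Delta\neq0$, let $m_p(v)$ be the number of cosets $G(Z_p)g$, with $g\in G(\Q_p)$, such that $gv\in V(\Z_p)$. For $v\in V(\Z)$, put $m(v)=\prod_pm_p(v)$. As $v'$ runs over the $G(\Z)$-orbits on $V(\Z)$ in the $G(\Q)$-class of $v$,
$$\sum_{v'}\frac1{m(v')\,\#\Stab_{G(\Z)}(v')}=\frac1{\#\Stab_{G(\Q)}(v)}.$$
The same identity holds for $m_p$, $\Z_p$ and $\Q_p$. (Proposition~3.6 and its proof.)

\item[(P4)] Over $\R$ and over each $\Z_p$, the measure on $V$ is locally $|\mathcal J|\,dg\,dA\,dB$ for a fixed $\mathcal J\in\Q^\times$. The volumes of the groups $G(\Z_p)$ are bounded. (Propositions~3.11 and 3.12.)
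\end{itemize}

The set $\{v\in V(\R):\Delta\neq0\}$ is a finite union of sets $V^{(i)}$, each containing one $G(\R)$-orbit above every $(A,B)$ with $\Delta$ of a certain sign. Let $\phi:V(\Z)\to[0,1]$ be $G(\Z)$-invariant, and let $\Omega\subset\{H<T\}$ be a set of pairs with $\Delta$ of that sign. We write $N_i(\phi;\Omega)$ for the number of generic $G(\Z)$-orbits in $V^{(i)}\cap V(\Z)$ with invariants in $\Omega$, each counted with weight $\phi(v)/\#\Stab_{G(\Z)}(v)$.

\begin{itemize}
\item[(P5)] There are a fundamental domain $\FF$ for $G(\Z)\backslash G(\R)$ inside a Siegel set, a compact semialgebraic set $G_0\subset G(\R)$, and a semialgebraic section $s_i$ of the invariant map on $V^{(i)}$, such that $N_i(\phi;\Omega)$ is a fixed multiple of
\begin{equation}\label{avg}
\int_{\FF}\ \sum_{\substack{v\in gG_0s_i(\Omega)\cap V(\Z)\\ v\ {\rm generic}}}\phi(v)\ dg .
\end{equation}
The multiset $gG_0s_i(\Omega)$ lies in a box with sides $O(\lambda\chi_j(g))$. Here $\lambda^{\dim V}=T^{5/6}$, and the torus weights $\chi_j$ of the coordinates satisfy $\prod_j\chi_j=1$ and $\chi_1\ll\chi_j$. The generic points whose first coordinate is zero contribute $O(T^{5/6-\delta})$ to (\ref{avg}), for some $\delta>0$. The nongeneric points whose first coordinate is nonzero would contribute $o(T^{5/6})$. (\S\S2.1--2.3. For $n=2$, no generic point has first coordinate zero.)

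\item[(P6)] Let $F$ be a large family. Put $\phi_F(v)=1/m(v)$ if $v$ is soluble over every $\Q_p$ and has the invariants of a curve in $F$, and put $\phi_F(v)=0$ otherwise. For every $\epsilon>0$, there is a periodic $G(\Z)$-invariant $\phi:V(\Z)\to[0,1]$ with $N_i(|\phi_F-\phi|;\Omega)\leq\epsilon T^{5/6}$ for all large $T$. The generic orbits with nontrivial stabilizer in $G(\Q)$ contribute $o(T^{5/6})$. (Theorem~2.21 and its proof, Proposition~3.18, and Lemma~2.4.)
\end{itemize}

The error bounds in (P5) and (P6) are proved in those papers for the whole region $H<T$. They count points with nonnegative weights, so they hold for every $\Omega$ in that region.

For $n\neq4$, the identity is the only nongeneric element of $S_n(E)$. The nongeneric elements of $S_4(E)$ form the image of $S_2(E)$. There are at most $\#S_2(E)$ of them, with equality when $E(\Q)[2]=0$.

\subsection{Counting in general regions}

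\begin{lemma}\label{count}
There are constants $\delta>0$ and $c_i>0$ with the following property. Suppose that $\Omega$ is semialgebraic of bounded complexity, and that $\phi$ is periodic modulo $M$ with mean value $\bar\phi$. Then
$$N_i(\phi;\Omega)\leq c_i\,\bar\phi\,\Vol(\Omega)+O(M^{\dim V}T^{5/6-\delta}).$$
For fixed $\phi$, we have $N_i(\phi;\Omega)=c_i\,\bar\phi\,\Vol(\Omega)+o(T^{5/6})$.
\end{lemma}

\begin{proof}
By (P5), we need only consider the points in (\ref{avg}) whose first coordinate is nonzero. These occur only when $\lambda\chi_1(g)\gg1$. In that case every projection of $gG_0s_i(\Omega)$ to a proper coordinate subspace has volume $O(T^{5/6}/(\lambda\chi_1(g)))$. Apply Davenport's lemma \cite[Proposition~2.6]{BS2} to each residue class modulo $M$. It shows that the sum of $\phi$ over the lattice points with nonzero first coordinate, generic or not, is
$$\bar\phi\,\Vol(gG_0s_i(\Omega))+O\bigl(M^{\dim V}T^{5/6}(\lambda\chi_1(g))^{-\eta}\bigr)$$
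for any $0<\eta\leq1$. On a Siegel set, Haar measure decays like a negative power of each torus parameter. So $\int_\FF\chi_1(g)^{-\eta}dg$ converges for small $\eta$. This bounds the integral of the error term, and it also shows that the set of $g$ with $\lambda\chi_1(g)\ll1$ has measure $O(\lambda^{-\eta})$. By (P4), $\Vol(gG_0s_i(\Omega))$ is a constant multiple of $\Vol(\Omega)$.

Discarding the nongeneric points can only lower the count, which proves the first assertion. By (P5) it lowers the count by $o(T^{5/6})$, which proves the second.
\end{proof}

For $\Omega\subset\R^2$, let $\Omega_T=\{(T^{1/3}A,T^{1/2}B):(A,B)\in\Omega\}$.

\begin{proposition}\label{regions}
Let $F$ be a large family, and let $\Omega\subset\R^2$ be a bounded set whose boundary has measure zero. As $T\to\infty$, the number of $E_{A,B}\in F$ with $(A,B)\in\Omega_T$ is $\mu(F)\Vol(\Omega)T^{5/6}+o(T^{5/6})$. The sum of $\#S_n(E)$ over these curves is $\sigma(n)\mu(F)\Vol(\Omega)T^{5/6}+o(T^{5/6})$.
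\end{proposition}

\begin{proof}
By scaling, and by approximating $\Omega$ from inside and outside, we may assume that $\Omega$ is semialgebraic and lies in one of the regions $\Omega^\pm=\{H<1,\ \pm\Delta>0\}$. The first assertion follows by counting lattice points under the conditions at finitely many primes. The remaining primes are controlled by \cite[Proposition~3.16]{BS2}.

By (P2), (P3) and (P6), the number of generic Selmer elements of these curves is $\sum_iN_i(\phi_F;\Omega_T)+o(T^{5/6})$, where $i$ runs over the $\R$-soluble $V^{(i)}$ of the given sign. Approximate $\phi_F$ by periodic functions as in (P6), and apply Lemma~\ref{count}. We find that this number is $c\,\Vol(\Omega)T^{5/6}+o(T^{5/6})$, where $c$ depends on $F$ and the sign but not on $\Omega$.

The number of nongeneric elements has the same form. For $n\neq4$ this is the first assertion. For $n=4$ it follows from the case $n=2$, since by (P6) the curves with rational $2$-torsion contribute $o(T^{5/6})$ there. So the sum of $\#S_n(E)$ is $c'\,\Vol(\Omega)T^{5/6}+o(T^{5/6})$, with $c'$ independent of $\Omega$. Taking $\Omega=\Omega^\pm$ and using Theorem~\ref{bs} gives $c'=\sigma(n)\mu(F)$.
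\end{proof}

\subsection{A uniformity estimate}

Let $\omega(q)$ be the number of prime factors of $q$, let $\rad(q)$ be their product, and let $\nu_p$ be the $p$-adic valuation.

\begin{proposition}\label{unif}
There are constants $c,\delta>0$ such that the following holds for all integers $q\geq1$ and all real $T\geq1$ and $U\geq1/32$. The sum of $\#S_n(E)$ over the curves satisfying
$$H(E)<T,\qquad u(E)\geq U,\qquad \nu_p(q(E))=\nu_p(q)\ \mbox{ for all }p\mid q$$
is
$$O\Bigl(\frac{c^{\,\omega(q)}}{q\,\rad(q)}\cdot\frac{T^{5/6}}U+q^c\,T^{5/6-\delta}\Bigr).$$
\end{proposition}

\begin{proof}
Let $\Omega=\{H<T,\ 0<|\Delta|\leq H/U\}$. Along each edge of the rectangle $H=1$, the function $\Delta$ has only simple zeros. By homogeneity, $\Vol(\Omega)\ll T^{5/6}/U$.

Let $p\mid q$ and $k=\nu_p(q)$. If $p\geq5$, let $\Sigma_p$ be the set of minimal pairs in $\Z_p^2$ for which $\nu_p(\Delta)$ exceeds the conductor exponent by exactly $k$. If $p\leq3$, let $\Sigma_p$ be the set of minimal pairs with $k\leq\nu_p(\Delta)\leq k+8$. Conductor exponents are at most $8$, so every curve being counted has $(A,B)\in\Sigma_p$. In all cases $\Sigma_p$ is defined modulo $p^{k+9}$, we have $\nu_p(\Delta)\leq k+8$ on $\Sigma_p$, and
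\begin{equation}\label{dens}
\Vol(\Sigma_p)\ll p^{-k-1}.
\end{equation}
For $p\geq5$, this bound is read off from the densities of the Kodaira types \cite[Table~1]{SSW}. For $p\leq3$, it holds because the gradient of $\Delta$ does not vanish on the compact set of minimal pairs.

Counting pairs $(A,B)\in\Omega$ in residue classes modulo $q^{10}$, we see that the number of curves is $O(\Vol(\Omega)\prod_{p\mid q}\Vol(\Sigma_p)+q^{20}T^{1/2})$. This is acceptable. It therefore suffices to count generic Selmer elements, as the nongeneric ones for $n=4$ are covered by the case $n=2$.

For $v\in V(\Z_p)$, put $\phi_p(v)=1/m_p(v)$ if the invariants of $v$ lie in $\Sigma_p$, and put $\phi_p(v)=0$ otherwise. Let $\phi=\prod_{p\mid q}\phi_p$. We have $\phi\geq1/m$ on the orbits that represent our Selmer elements. By (P1)--(P3), each generic Selmer element thus contributes at least $n^{-2}$ to $\sum_iN_i(\phi;\Omega)$, where in each term $\Omega$ is restricted to the appropriate sign. To apply Lemma~\ref{count}, we bound the mean and the period of $\phi$.

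By (P1), there are at most $\#H^1(\Q_p,E_{A,B}[n])\leq n^6$ orbits of $G(\Q_p)$ with invariants $(A,B)$. By (P3), the $G(\Z_p)$-orbits inside any one of them have total weight at most $1$, when weighted by $\phi_p/\#\Stab_{G(\Z_p)}$. Hence (P4) and (\ref{dens}) give $\int_{V(\Z_p)}\phi_p\ll p^{-k-1}$, and so
$$\bar\phi\leq\frac{c^{\,\omega(q)}}{q\,\rad(q)}.$$

Next, let $V^\circ=\{\Delta\neq0\}\subset V$. By (P1), all points of $V^\circ$ have closed orbits and finite stabilizers, so $G$ acts properly on $V^\circ$ \cite[Corollary~2.5]{GIT}. The map $(g,v)\mapsto(gv,v)$ from $G\times V^\circ$ to $V^\circ\times V^\circ$ is then proper and affine, hence finite. So each matrix entry of $g$, acting on $V$, satisfies a monic equation whose coefficients are polynomials over $\Q$ in $v$, $gv$ and $\Delta(v)^{-1}$. It follows that there are positive integers $c_1$ and $c_2$, independent of $p$, such that
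$$v,\,gv\in V(\Z_p)\cap V^\circ(\Q_p)\quad\Longrightarrow\quad c_1\Delta(v)^{c_2}\,g\,V(\Z_p)\subset V(\Z_p).$$
Recall that $k\geq1$, and that $\nu_p(\Delta)\leq k+8$ on the support of $\phi_p$. Suppose that $v$ lies in this support and that $v'\equiv v\pmod{p^{c_3k}}$, where $c_3$ is a large constant. Then $v'$ also lies in the support, and $gv$ is integral exactly when $gv'$ is. Thus $\phi_p(v')=\phi_p(v)$.

So $\phi$ is periodic modulo $q^{c_3}$, and the proposition follows from Lemma~\ref{count}.
\end{proof}

\subsection{Proofs of the main theorems (Theorems \ref{main}, \ref{mainall} and \ref{uncond})}\label{secproofs}

For the curves of large height we use the following count.

\begin{theorem}[{\cite[Proposition~3.2]{JOP}}]\label{jop}
Assume Vojta's inequality. Uniformly for $Y>0$, there are $O_\epsilon(X^{5/6+\epsilon}Y^{-1/6})$ elliptic curves with $AB\neq0$, $C(E)<X$ and $H(E)/C(E)>Y$. There are $O_\epsilon(X^{1/2+\epsilon})$ curves with $AB=0$ and $C(E)<X$.
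\end{theorem}

Fix a nonempty large family $F$. With $c$ and $\delta$ as in Proposition~\ref{unif}, where we may take $\delta<5/6$, choose $0<\theta<1$ so small that
\begin{equation}\label{theta}
(c+1)\theta+(1+\theta)(5/6-\delta)<5/6.
\end{equation}

\vspace{.05in}
\noindent{\bf Ordering by conductor.} Fix a large number $Q$, and let $X$ satisfy $X^\theta\geq Q^2$. We divide the curves $E\in F$ with $C(E)<X$ into three classes:
\begin{itemize}
\item[(i)] $q(E)\leq Q$ and $u(E)\leq Q$;
\item[(ii)] $\max\{q(E),u(E)\}>Q$ and $q(E)u(E)\leq X^\theta$;
\item[(iii)] $q(E)u(E)>X^\theta$.
\end{itemize}

The conductor exponent at $p$ is locally constant on $\{\Delta\neq0\}$, and it equals $\nu_p(\Delta)$ when $p^2\nmid\Delta$. Hence $F_q=\{E\in F:q(E)=q\}$ is a large family for each $q$. Let $\Omega=\{0<|\Delta|<1,\ H\leq Q|\Delta|\}$. Class (i) consists of the curves in $F_q$ with $(A,B)\in\Omega_{qX}$, for $q\leq Q$. By Proposition~\ref{regions},
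\begin{equation}\label{one}
\sum_{\rm(i)}1=(a_Q+o(1))X^{5/6},\qquad\sum_{\rm(i)}\#S_n(E)=(\sigma(n)a_Q+o(1))X^{5/6},
\end{equation}
where $a_Q=\Vol(\Omega)\sum_{q\leq Q}q^{5/6}\mu(F_q)$. The numbers $a_Q$ are nondecreasing in $Q$, and are positive for large $Q$.

Split class (ii) according to the value $q=q(E)$ and the power $U\geq1/32$ of $2$ with $U\leq u(E)<2U$. Then $qU\leq X^\theta$ and $H(E)<2qUX$. Apply Proposition~\ref{unif} with $T=2qUX$. By (\ref{theta}), the second terms in that bound sum to $o(X^{5/6})$. Therefore
\begin{equation}\label{two}
\sum_{\rm(ii)}\#S_n(E)\ll(\epsilon_Q+o(1))X^{5/6},\qquad\mbox{where}\quad\epsilon_Q=\sum_{\max\{q,2U\}>Q}\frac{c^{\,\omega(q)}}{q^{1/6}\,\rad(q)\,U^{1/6}}.
\end{equation}
The full series converges: the sum over $U$ is geometric, and the sum over $q$ has Euler factors $1+O(p^{-7/6})$. Thus $\epsilon_Q\to0$ as $Q\to\infty$. The number of curves in class (ii) satisfies the same bound.

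Now put $\kappa=1+\theta$. The condition $H(E)\leq C(E)^\kappa$ excludes all of class (iii). It excludes only boundedly many curves of class (i), since those curves have $C(E)^\theta<Q^2$ and $H(E)\leq Q^2C(E)$. Letting first $X$ and then $Q$ tend to infinity in (\ref{one}) and (\ref{two}) proves Theorem~\ref{uncond}(a).

If we assume Vojta's inequality, then Theorem~\ref{jop} and Corollary~\ref{pointwise}(a) give
\begin{equation}\label{three}
\sum_{\rm(iii)}\#S_n(E)\ll_\epsilon X^\epsilon\bigl(X^{5/6-\theta/6}+X^{1/2}\bigr)=o(X^{5/6})
\end{equation}
for small $\epsilon$. Together with (\ref{one}) and (\ref{two}), this proves Theorem~\ref{mainall} for the conductor, and in particular Theorem~\ref{main}.

\vspace{.1in}
\noindent{\bf Ordering by minimal discriminant.} The ratio $\Delta/\Delta_{\min}(E)$ divides $6^{12}$, and its value splits $F$ into finitely many large families. So Proposition~\ref{regions} gives the analogue of (\ref{one}) for the curves with $|\Delta_{\min}(E)|<X$ and $u(E)\leq Q$. For those with $Q<u(E)\leq X^\theta$, apply Proposition~\ref{unif} with $q=1$ and $T\asymp UX$. They contribute $O((Q^{-1/6}+o(1))X^{5/6})$ to the sum of $\#S_n(E)$. The remaining curves have $C(E)<X$ and $q(E)u(E)>X^\theta$, so (\ref{three}) applies to them. This completes the proof of Theorem~\ref{mainall}.

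\vspace{.1in}
\noindent{\bf Ordering by Faltings height.} By \cite{Sil}, the Faltings height satisfies $e^{12h_{\rm Fal}(E)}=|\Delta_{\min}(E)|\,\psi(j(E))$, where $\psi$ is continuous and $\psi(j)\asymp(1+|j|)/\log^6(2+|j|)$. Since $1+|j(E)|\asymp u(E)$, a curve with $e^{12h_{\rm Fal}(E)}<X$ has
$$H(E)\ll X\log^6(2+u(E)).$$
As $u(E)\leq H(E)$, such a curve also has $u(E)\ll X^2$.

The curves with $u(E)\leq Q$ are counted by Proposition~\ref{regions}, applied to the same finitely many families and to the region $\{0<|\Delta|\psi(j)<1,\ H\leq Q|\Delta|\}$. For the others, apply Proposition~\ref{unif} with $q=1$ and $T\asymp X\log^6(2+U)$, for $O(\log X)$ dyadic values of $U$. Their total contribution is $O((Q^{-1}\log^5Q+o(1))X^{5/6})$. Letting $Q\to\infty$ proves Theorem~\ref{uncond}(b). $\Box$

\begin{thebibliography}{99}

\bibitem{BS2} M.~Bhargava and A.~Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, {\it Ann.\ of Math.} {\bf 181} (2015), 191--242.

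\bibitem{BS3} M.~Bhargava and A.~Shankar, Ternary cubic forms having bounded invariants, and the existence of a positive proportion of elliptic curves having rank $0$, {\it Ann.\ of Math.} {\bf 181} (2015), 587--621.

\bibitem{BS4} M.~Bhargava and A.~Shankar, The average number of elements in the $4$-Selmer groups of elliptic curves is $7$, arXiv:1312.7333.

\bibitem{BS5} M.~Bhargava and A.~Shankar, The average size of the $5$-Selmer group of elliptic curves is $6$, and the average rank is less than $1$, arXiv:1312.7859.

\bibitem{BSS} M.~Bhargava, A.~Shankar and A.~Swaminathan, The second moment of the size of the $2$-Selmer group of elliptic curves, arXiv:2110.09063.

\bibitem{BSTTTZ} M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman and Y.~Zhao, Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves, {\it J.\ Amer.\ Math.\ Soc.} {\bf 33} (2020), 1087--1099.

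\bibitem{BSW} M.~Bhargava, A.~Shankar and X.~Wang, Geometry-of-numbers methods over global fields II: Coregular representations, arXiv:2604.16978.

\bibitem{BrSi} A.~Brumer and J.~H.~Silverman, The number of elliptic curves over $\Q$ with conductor $N$, {\it Manuscripta Math.} {\bf 91} (1996), 95--102.

\bibitem{CHM} L.~Caporaso, J.~Harris and B.~Mazur, Uniformity of rational points, {\it J.\ Amer.\ Math.\ Soc.} {\bf 10} (1997), 1--35.

\bibitem{CK} S.~Chan and P.~Koymans, Counting elliptic curves by discriminant, arXiv:2611.31390.

\bibitem{Duke} W.~Duke, Bounds for arithmetic multiplicities, {\it Proceedings of the International Congress of Mathematicians} (Berlin, 1998), Vol.~II, 163--172.

\bibitem{JOP} K.~Jeong, G.~Oh and J.~Park, Counting elliptic curves over $\Q$ by conductor, arXiv:2612.24983.

\bibitem{McK} D.~McKinnon, Vojta's conjecture implies the Batyrev--Manin conjecture for $K3$ surfaces, {\it Bull.\ Lond.\ Math.\ Soc.} {\bf 43} (2011), 1111--1118.

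\bibitem{GIT} D.~Mumford, J.~Fogarty and F.~Kirwan, {\it Geometric Invariant Theory}, 3rd ed., Springer, 1994.

\bibitem{PTW} L.~B.~Pierce, C.~L.~Turnage-Butterbaugh and M.~M.~Wood, On a conjecture for $\ell$-torsion in class groups of number fields: from the perspective of moments, arXiv:1902.02008.

\bibitem{Schmidt} W.~M.~Schmidt, Number fields of given degree and bounded discriminant, {\it Ast\'erisque} {\bf 228} (1995), 189--195.

\bibitem{SSW} A.~N.~Shankar, A.~Shankar and X.~Wang, Families of elliptic curves ordered by conductor, arXiv:1904.13063.

\bibitem{ST} A.~Shankar and T.~Taniguchi, Secondary terms in the first moment of $|{\rm Sel}_2(E)|$, arXiv:2412.00995.

\bibitem{Sil} J.~H.~Silverman, Heights and elliptic curves, in {\it Arithmetic Geometry}, Springer, 1986, 253--265.

\bibitem{Vojta} P.~Vojta, A more general $abc$ conjecture, {\it Internat.\ Math.\ Res.\ Notices} (1998), no.~21, 1103--1116.

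\end{thebibliography}

\end{document}
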